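# Spin correlations of the critical Ising model on curved spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a smooth Riemannian metric on the two-sphere. Consider the Ising model on an acute geodesic triangulation of mesh $\delta$, with the couplings
$$\sinh 2J_e=\ell_e^*/\ell_e$$
proposed by Brower and Owen, where $\ell_e$ and $\ell_e^*$ are the lengths of the edge $e$ and of its dual. Suppose that the circumradii of adjacent triangles differ by $o(\delta^{3/2})$. We prove that all spin correlations converge to those of the Ising conformal field theory in the metric $g$, once each spin is divided by $2^{1/6}e^{3\zeta'(-1)/2}R^{1/8}$, with $R$ the local circumradius. The conclusion can fail when the circumradii differ by $O(\delta^{3/2})$.

## 1. Introduction

Consider a triangulation $T$ of a Riemannian sphere $(S^2,g)$ by small geodesic triangles, and the Ising measure
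$$\mathbf P(\sigma)\propto\exp\Big(\sum_{e=uu'}J_e\sigma_u\sigma_{u'}\Big),\qquad \sigma_u=\pm1, \tag{1.1}$$
with spins on the vertices. To each face $v$ we assign the Euclidean triangle with the same side lengths. Let $R_v$ be its circumradius, and let $\alpha_e,\beta_e$ be the angles opposite to $e$ in the two triangles containing $e$. Brower and Owen [2] proposed that the choice
$$\sinh 2J_e=\frac{\ell_e^*}{\ell_e}=\frac{\cot\alpha_e+\cot\beta_e}{2} \tag{1.2}$$
produces the Ising conformal field theory on the sphere as the mesh tends to zero. This is the basic case of the *affine conjecture* [3], which says that a lattice theory can be placed on a curved manifold by tuning it on each tangent plane.

The predicted limit is explicit. By uniformization we may write $g=e^{2\varphi}g_0$, where $g_0$ is the metric of the unit sphere in $\mathbb R^3$. Let $d(x,y)$ be the chordal distance. For even $n$, the planar formula of [10] and Weyl covariance give
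$$\mathcal S_g(x_1,\dots,x_n)=\prod_{j=1}^ne^{-\varphi(x_j)/8}\Big(2^{-n/2}\sum_{s}\prod_{i<j}d(x_i,x_j)^{s_is_j/2}\Big)^{1/2}. \tag{1.3}$$
Here and below, $s$ runs over the vectors in $\{\pm1\}^n$ with zero sum.

In the plane, convergence of spin correlations was proved by Chelkak, Hongler and Izyurov [6] for the square lattice. It was extended to isoradial graphs by Chelkak, Izyurov and Mahfouf [7], and to critical doubly periodic graphs by Mahfouf [14]. Lis [13] proved criticality for models on circle patterns. On Chelkak's more general s-embeddings [4], limits of interfaces and of energy correlations were obtained in [17, 15]. Chelkak and Wei [9] indicate how to deduce convergence of spin correlations normalized by one-arm probabilities, which leaves the normalization unidentified.

For curved surfaces the evidence has been numerical. The simulations in [2, 18] show that rotational symmetry is not recovered on the standard icosahedral mesh. It appears to be recovered when the mesh is adjusted to have nearly equal circumradii and perimeters.

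We prove the proposal of Brower and Owen for every smooth metric on $S^2$, and we determine the normalization. The hypotheses concern a family of models indexed by $\delta\to0$.

**Assumption 1.1.** *Suppose that*

(a) *for some constant $K$, all faces have diameter at most $K\delta$, all edges have length at least $\delta/K$, and $\alpha_e,\beta_e\le\pi/2-1/K$;*

(b) *$\omega:=\max|R_v/R_{v'}-1|\to0$, where the maximum is over adjacent faces;*

(c) *$\max_e|J_e-J_e^\circ|=o(\delta)$, where*
$$J_e^\circ:=\tfrac14\log\big(\cot\tfrac{\alpha_e}2\,\cot\tfrac{\beta_e}2\big). \tag{1.4}$$

**Remark 1.2.** For a planar triangulation, (1.4) is the Kramers–Wannier dual of the coupling in [13]. It is also the coupling simulated in [18]. The couplings (1.2) and (1.4) are smooth symmetric functions of $(\alpha_e,\beta_e)$, and on the diagonal both equal the critical coupling of the flat lattice [1]. By the law of sines, $|\alpha_e-\beta_e|=O(\omega)$, so they differ by $O(\omega^2)$. Thus (1.2) satisfies (b) and (c) whenever adjacent circumradii differ by $o(\delta^{3/2})$. On the round sphere one may use chords in place of geodesic lengths, since this changes $J_e$ by $O(\delta^2)$.

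For a vertex $u$, let $R_u$ be the circumradius of any face containing $u$. Put $\mathcal C=2^{1/6}e^{3\zeta'(-1)/2}$.

**Theorem 1.3.** *Under Assumption 1.1, for every even $n$,*
$$\mathbf E[\sigma_{u_1}\cdots\sigma_{u_n}]=(1+o(1))\prod_{j=1}^n\big(\mathcal C R_{u_j}^{1/8}\big)\;\mathcal S_g(u_1,\dots,u_n) \tag{1.5}$$
*as $\delta\to0$, uniformly over vertices whose mutual distances are bounded below. For $n=2$ it suffices that $d(u_1,u_2)/\delta\to\infty$.*

The limit therefore depends on the mesh only through the circumradius at the marked points, and perimeters play no role. In particular, the symmetry breaking observed in [2, 18] can be computed.

**Corollary 1.4.** *Divide each face of an icosahedron inscribed in the round sphere into $\delta^{-2}$ equilateral triangles, project radially, and use (1.2) or (1.4). If $u\to x$ and $q\to y\ne x$, then*
$$\delta^{-1/4}\mathbf E[\sigma_u\sigma_q]\to\mathcal C^2\,\frac{(\varrho(x)\varrho(y))^{1/8}}{d(x,y)^{1/4}},\qquad \varrho(x)=(3-\sqrt5)\prod_{i=1}^3\big(1-(x\cdot t_i)^2\big)^{1/2},$$
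*where $t_1,t_2,t_3$ are unit vectors along the sides of the icosahedral face below $x$.*

The function $\varrho$ is not constant, so this limit is not rotation invariant. Dividing each spin by $R_u^{1/8}$ restores the symmetry without moving any vertex. The same vertices, joined by $g$-geodesics, give admissible triangulations for every metric $g$.

For the couplings (1.2), the condition in Remark 1.2 is sharp.

**Theorem 1.5.** *There are triangulations of the round sphere satisfying Assumption 1.1(a), with adjacent circumradii differing by $O(\delta^{3/2})$, for which the model with couplings (1.2) has the following property. For no positive weights $w_\delta(u)$ is*
$$\mathbf E[\sigma_u\sigma_q]=(1+o(1))\,w_\delta(u)w_\delta(q)\,d(u,q)^{-1/4}$$
*valid uniformly over pairs at distance bounded below.*

As in [6], we move one spin at a time and read off the change of the correlation from a spinor observable. We use a contour identity from [7], and the fact that a circle pattern is an s-embedding [4, 13]. In [6, 7] each step is evaluated through precise expansions of explicit kernels, which are unavailable here. We replace them by a weighted perturbation estimate on the whole sphere and a summation by parts along the path of the spin. The errors are summable over scales. This allows us to freeze the geometry at each spin and take the normalization from the flat isoradial model.

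**Remark 1.6.** Our results concern the Ising model in genus zero. They do not address higher genus, or the other field theories considered in [3].

Section 2 introduces the spinors and states the results we quote. Section 3 contains the estimates. Theorem 1.3 is proved for $n=2$ in Section 4 and in general in Section 5, which also contains the proof of Corollary 1.4. Theorem 1.5 is proved in Section 6.

## 2. Preliminaries

### 2.1. Notation

Let $V$ and $V^*$ be the sets of vertices and faces, and $\Lambda=V\cup V^*$. We write $\sigma_B=\prod_{u\in B}\sigma_u$, and $D(z,\rho)$ for a disc. Constants, including those implicit in $O(\cdot)$ and $\asymp$, depend only on $g$, $K$ and $n$. Set
$$m:=\delta+\omega+\delta^{-1}\max_e|J_e-J_e^\circ|. \tag{2.1}$$
Parts (b) and (c) of Assumption 1.1 say that $m\to0$. In Sections 2 and 3 we assume only part (a) and that $m$ is small.

A *chart* is a stereographic coordinate $z$, taken after any rotation and restricted to $|z|\le4N$. The constant $N$ is so large that any $n+2$ points lie in $\{|z|\le N-2\}$ for some chart. Write $g=e^{2\psi}|dz|^2$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Since $d(z,z')=2|z-z'|/(\langle z\rangle\langle z'\rangle)$ and $\sum s_j=0$,
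$$\mathcal S_g=(2^{1-n/2}\mathcal Z)^{1/2}\prod_je^{-\psi(z_j)/8},\qquad \mathcal Z=\sum_{s:\,s_1=1}\pi_s,\qquad \pi_s=\prod_{i<j}|z_i-z_j|^{s_is_j/2}. \tag{2.2}$$

### 2.2. Kites

In a chart, replace each face by the straight triangle with the same vertices, and place $v\in V^*$ at its circumcentre. Geodesics have bounded curvature in the chart, so the angles change by $O(\delta)$ and we obtain a uniformly acute planar triangulation. Its adjacent circumradii have ratio $1+O(m)$.

An edge $uu'$ with adjacent faces $v,v'$ spans a kite $(u,v,u',v')$, and these kites tile the chart. Let $\tilde J_e$ be (1.4) evaluated at the angles $\tilde\alpha_e,\tilde\beta_e$ of the straight triangles.

**Lemma 2.1.** *We have $\tilde J_e=J_e^\circ+O(\delta^2+\delta\omega)$. In particular, $\Delta_e:=J_e-\tilde J_e=O(m\delta)$.*

*Proof.* Points $z,z'$ within $O(\delta)$ of $u$ are at $g$-distance $e^{(\psi(z)+\psi(z'))/2}|z-z'|(1+O(\delta^2))$. The Möbius map
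$$M(z)=\frac{e^{\psi(u)}(z-u)}{1-\partial\psi(u)(z-u)}$$
satisfies $\log|M'|=\psi+O(\delta^2)$ there, and $|M(z)-M(z')|=|M'(z)M'(z')|^{1/2}|z-z'|$. Hence $\alpha_e,\beta_e$ agree up to $O(\delta^2)$ with the angles of the straight triangles spanned by the images of the vertices under $M$.

The sum of these two angles is the argument of a cross-ratio, so it is Möbius invariant. Thus $\tilde\alpha_e+\tilde\beta_e=\alpha_e+\beta_e+O(\delta^2)$. Each angle changes by $O(\delta)$, and the two partial derivatives of (1.4) differ by $O(\omega)$. Taylor's formula gives the claim. ∎

### 2.3. Spinors

A *corner* is a pair $c=(u,v)$ in which $u$ is a vertex of the face $v$. In a chart, the corners are the sides of the kites. Join two corners if they are consecutive sides of a kite. The faces of the resulting graph $\Upsilon$ correspond to the kites and to the points of $\Lambda$.

For $A\subset\Lambda$, take the double cover of $\Upsilon$ branched around all faces except those in $A$. An *$A$-spinor* is a real function on this cover with opposite values on the two sheets.

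Write a kite counterclockwise as $(u,v,u',v')$, and lift the path
$$c_1=(u',v),\quad c_2=(u,v),\quad c_3=(u,v'),\quad c_4=(u',v').$$
An $A$-spinor $X$ is an *$A$-solution* if, on every kite, the values $X_j=X(c_j)$ satisfy
$$X_3=X_2\cosh2J_e-X_1\sinh2J_e,\qquad X_4=X_2\sinh2J_e-X_1\cosh2J_e. \tag{2.3}$$
The two counterclockwise labellings give the same condition. We fix one for each kite.

Let $B\subset V$ have odd cardinality and let $p\in V^*$. The order–disorder correlator $(u,v)\mapsto\mathbf E[\sigma_u\sigma_B\mu_v\mu_p]$ of Kadanoff and Ceva [12] is a $(B\cup\{p\})$-solution, which we call $X_{B,p}$; see [5] or [7, Section 2]. Here $\mu_v\mu_p$ is the product of $e^{-2J_e\sigma\sigma'}$ over the edges crossed by a dual path from $p$ to $v$, and (2.3) expresses the identity $e^{-2J\sigma\sigma'}=\cosh2J-\sigma\sigma'\sinh2J$. At a corner $(u,p)$,
$$|X_{B,p}(u,p)|=\mathbf E[\sigma_u\sigma_B]>0. \tag{2.4}$$

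In a chart put $\xi(c)=\sqrt{v-u}$, continued so that its values at adjacent corners make an acute angle. It changes sign around every face of $\Upsilon$. On a kite, let $k^2=(u'-u)/2$, $\sinh2t=\cot\tilde\alpha_e$ and $\sinh2t'=\cot\tilde\beta_e$, where $\tilde\alpha_e$ belongs to $v$. Then
$$\begin{aligned}\xi_1&=k(\sinh t-i\cosh t),&\xi_2&=k(\cosh t-i\sinh t),\\ \xi_3&=k(\cosh t'+i\sinh t'),&\xi_4&=k(\sinh t'+i\cosh t').\end{aligned}$$
Since $t+t'=2\tilde J_e$, the function $\xi$ satisfies (2.3) with $\tilde J_e$ in place of $J_e$.

Given an $A$-spinor $X$, define $F$ on each kite by $X_j=\operatorname{Re}(F\xi_j)$ for $j=1,2$. This is a two-valued function, constant on kites, which changes sign exactly around the points of $A$. Where (2.3) holds,
$$X_3=\operatorname{Re}(F\xi_3)\cosh2\Delta_e+\operatorname{Re}(F\xi_4)\sinh2\Delta_e, \tag{2.5}$$
and the same is true with 3 and 4 interchanged. So $X=\operatorname{Re}(F\xi)+O(m\delta^{3/2}|F|)$ on all four sides. If $F'$ is the corresponding function in a second chart $z'$, then on each common kite
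$$F'\sqrt{dz'/dz}=F+O(\delta|F|). \tag{2.6}$$

A *$\rho$-contour about $a$* is a simple counterclockwise cycle $\gamma$ of kite sides which surrounds $a$ and stays within $O(\delta)$ of the circle $|z-a|=\rho$. It has $O(\rho/\delta)$ sides. Put
$$[X,Y]=\sum_{c\in\gamma}\pm X(c)Y(c),$$
with the plus sign when $c=(u,v)$ is traversed from $u$ to $v$. For a two-valued holomorphic function $f$, write $f^\sharp(c)=\operatorname{Re}(f(v)\xi(c))$. Part (ii) of the next lemma is the contour identity of [7].

**Lemma 2.2.** (i) *For every solution $X$ we have $[X,X]=0$.*

(ii) *Let $c=(u,v)$ be a corner in the interior of $\gamma$. If, inside $\gamma$, $X$ is a $\{v\}$-solution and $Y$ is a $\{u\}$-solution, then $|[X,Y]|=2|X(c)Y(c)|$.*

(iii) *If $f,y$ are $O(\rho^{-1/2})$ on the annulus $2\rho/3<|z-a|<4\rho/3$ and both change sign around it, then*
$$[f^\sharp,y^\sharp]=\tfrac12\operatorname{Re}\oint fy\,dz+O(\delta/\rho).$$

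*Proof.* By (2.3), $X_2Y_2-X_1Y_1+X_4Y_4-X_3Y_3=0$. Summing over the kites inside $\gamma$ gives (i).

In (ii), the product $XY$ changes sign exactly around the faces $u$ and $v$ of $\Upsilon$. Split $c$ into two copies, one for each adjacent kite. This merges the two faces, so $XY$ becomes single-valued, with opposite values at the two copies. In the sum over kites all interior sides cancel except $c$, which is counted twice.

For (iii), note that
$$2f^\sharp y^\sharp=\operatorname{Re}\big(f(v)y(v)(v-u)\big)+\operatorname{Re}\big(f(v)\overline{y(v)}\big)|v-u|.$$
The last terms cancel on the two sides of $\gamma$ that meet at $v$, because these sides have equal length. What remains is a Riemann sum. ∎

### 2.4. Isoradial graphs

Take a sequence of models with $m\to0$, and rescale a chart by $1/\delta$ around a point of $\Lambda$. Along a subsequence, the kites converge locally to a rhombic tiling of the plane with angles bounded below. The couplings converge to the critical isoradial ones, $\sinh2J_e=\cot\alpha_e$. We use two facts about such tilings, in which $R$ denotes the side of the rhombi.

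**(I1)** The free and wired infinite-volume limits coincide, and
$$\mathbf E[\sigma_u\sigma_q]=(1+o(1))\,\mathcal C^2(R/|u-q|)^{1/4}\qquad\text{as }|u-q|/R\to\infty,$$
uniformly over tilings with a given angle bound. See [7, Theorem 1.1 and Section 2], which builds on [8].

**(I2)** For each vertex $a$ of the tiling there is an $\{a\}$-solution $\Gamma_a$ whose function $F$ satisfies $(z-a)F(z)^2\to\tau_a$ as $z\to\infty$. Here $\tau_a=1$ if $a$ carries a spin, and $\tau_a=-1$ otherwise. This is [7, Theorem 3.16] in our normalization; the construction goes back to Dubédat [11].

## 3. Some estimates for spinors

For $c=(u,v)$, let $F(c)$ be the value of $F$ to the left of the segment from $u$ to $v$. Let $\nabla_cF$ be this value minus the value to the right. For $w\in\Lambda$, let $F_0,\dots,F_k$ be the successive values of $F$ in one counterclockwise turn around $w$, so that $F_k=\pm F_0$. Put
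$$Q_w=\sum_{j=1}^k\operatorname{Im}(\overline{F_{j-1}}F_j),\qquad E_w=\sum_{j=1}^k|F_j-F_{j-1}|^2.$$

**Lemma 3.1.** *Let $X$ be an $A$-solution. If $w\notin A$, then*
$$Q_w\ge C^{-1}E_w-C(m\delta)^2\max_j|F_j|^2.$$
*If $w\in A$, all $\Delta_e$ vanish, and $X$ vanishes at some corner at $w$, then $Q_w\ge0$.*

*Proof.* First let all $\Delta_e$ vanish. Let $\theta_j$ be the argument of $\xi$ on the side between $F_{j-1}$ and $F_j$, and put $\theta_{k+1}=\theta_1+\pi$. The gaps $\theta_{j+1}-\theta_j$ are bounded below. Define $h(\theta)=\operatorname{Re}(e^{i\theta}F_j)$ on $[\theta_j,\theta_{j+1}]$. This function is continuous and solves $h''+h=0$ on each interval. Integration by parts gives
$$\int_{\theta_1}^{\theta_1+\pi}(h'^2-h^2)\,d\theta=\sum_jh(\theta_j)\big(h'(\theta_j-)-h'(\theta_j+)\big)=Q_w.$$

If $w\notin A$, then $h(\theta+\pi)=-h(\theta)$, so $h$ has only odd frequencies. Write $h=\operatorname{Re}(e^{i\theta}F_*)+h_1$, where $h_1$ has frequencies of modulus at least 3. Then
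$$Q_w\ge\tfrac45\int(h_1'^2+h_1^2)\,d\theta=\tfrac45\sum_j(\theta_{j+1}-\theta_j)|F_j-F_*|^2\ge C^{-1}E_w.$$
In the second case of the lemma, we may start at the corner where $X$ vanishes. Then $h$ vanishes at both ends of an interval of length $\pi$, and Wirtinger's inequality gives $Q_w\ge0$.

For general $\Delta_e$ and $w\notin A$, apply the above to the numbers $\hat F_j$ that represent $X$ exactly on the two sides of the $j$th kite meeting at $w$. By (2.5), $\hat F_j=F_j+O(m\delta|F_j|)$. Since $Q_w$ is unchanged when a constant is added to $F$, it is a bounded quadratic form in the differences $F_j-F_{j-1}$. Young's inequality gives the stated bound. ∎

Each corner $c=(u,v)$ contributes opposite terms to $Q_u$ and $Q_v$. Hence, for any cutoff $\chi$,
$$\sum_w\chi(w)Q_w\le\sum_c|\chi(u)-\chi(v)|\,|F(c)|\,|\nabla_cF|. \tag{3.1}$$
If the support of $\chi$ lies in a disc free of $A$, we may replace $F(c)$ by $F(c)-b$ for any constant $b$. Applying (3.1) to $\chi^2$ in such a disc, with Lemma 3.1 and the Cauchy–Schwarz inequality, yields
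$$\sum_w\chi(w)^2E_w\le C\sum_c|\chi(u)-\chi(v)|^2|F(c)|^2+C(m\delta)^2\sup|F|^2\sum_w\chi(w)^2. \tag{3.2}$$

**Lemma 3.2.** *There is $\eta\in(0,1/4)$ with the following property. Let $C\delta\le\rho\le1$. Suppose that $D(z_0,2\rho)$ is free of $A$, and that (2.3) holds and $|F|\le1$ there. Then there is a holomorphic $f$ on $D(z_0,\rho)$ with*
$$|F-f|\le C\big((\delta/\rho)^\eta+m\rho\big).$$

*Proof.* Write $E(z,r)=\sum_{|w-z|<r}E_w$. By (3.2), $E(z_0,7\rho/4)\le C$.

Let $z\in D(z_0,3\rho/2)$ and $C\delta\le r\le\rho/16$. In (3.1), take $\chi$ equal to 1 on $D(z,2r)$ and to 0 outside $D(z,3r)$, and let $b$ be the mean of $F$ on the annulus between them. The Poincaré inequality gives
$$E(z,r)\le C\big(E(z,4r)-E(z,r)\big)+Cm^2r^2.$$
Adding $CE(z,r)$ to both sides and iterating, as in Widman's hole-filling argument, we get $E(z,r)\le C(r/\rho)^{4\eta}$ for some $\eta\in(0,1/4)$. In particular,
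$$|\nabla_cF|\le C(\delta/\rho)^{2\eta}\qquad\text{in }D(z_0,3\rho/2). \tag{3.3}$$

Let $\phi$ be smooth and supported in this disc. Stokes' formula on each kite gives
$$\int F\,\bar\partial\phi\,dA=\frac1{2i}\sum_c\nabla_cF\int_u^v\phi\,dz.$$
Moreover,
$$(v-u)\nabla_cF=2\xi\operatorname{Re}(\xi\nabla_cF)-|v-u|\,\overline{\nabla_cF}.$$
The last term sums to zero over the corners at a fixed $v$, since $|v-u|$ is the circumradius and the differences telescope. Therefore
$$\int F\,\bar\partial\phi\,dA=-i\sum_c\phi(v)\,\xi\operatorname{Re}(\xi\nabla_cF)+O\Big(\delta^2\sum_c|\nabla_cF|\sup_c|\nabla\phi|\Big). \tag{3.4}$$
By (2.5), $|\xi\operatorname{Re}(\xi\nabla_cF)|\le Cm\delta^2$.

Now let $\chi$ be a smooth cutoff in $D(z_0,3\rho/2)$ that equals 1 on $D(z_0,5\rho/4)$. Let $\chi_0$ be smooth and radial, equal to 0 near the origin and to 1 outside the unit disc. For $z\in D(z_0,\rho)$ take
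$$\phi(\zeta)=\frac{\chi(\zeta)\,\chi_0((\zeta-z)/\delta)}{\pi(\zeta-z)}.$$
The right side of (3.4) is then $O(m\rho+(\delta/\rho)^{2\eta}\log(\rho/\delta))$. On the left side, the term with $\bar\partial\chi_0$ is the integral of $F$ against a kernel of size $O(\delta^{-2})$ and total mass 1 on $D(z,\delta)$. It equals $F(z)+O((\delta/\rho)^{2\eta})$. The term with $\bar\partial\chi$ is holomorphic in $z$, and we take it to be $-f(z)$. ∎

We next pass to the whole sphere. Let $A\subset\{|z|\le N\}$, and extend $F$ to $|z|>2N$ by $F(z)=z^{-1}F'(-1/z)$, where $F'$ is computed in the chart $-1/z$. Fix odd positive weights $k_a$, $a\in A$, with bounded sum $2\nu+2$, where $\nu\ge0$ is an integer. Put
$$P(z)=\prod_{a\in A}(z-a)^{k_a},\qquad \|X\|=\sup_z\,\langle z\rangle^{-\nu}|F(z)|\prod_{a\in A}(\delta+|z-a|)^{k_a/2}.$$
Unless stated otherwise, all weights equal 1. Let $d(z)$ be the chordal distance from $z$ to $A$. The function $\Phi=F\sqrt P$ is single-valued on $\{d\ge C\delta\}$.

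**Proposition 3.3.** *Let $X$ be an $A$-spinor with $\|X\|=1$ which satisfies (2.3) outside an $O(\delta)$-neighbourhood of $A$. There are a polynomial $\Pi$ of degree at most $\nu$, with bounded coefficients, and a continuous function $\Theta$ such that*
$$|\Phi-\Pi-\Theta|\le C\langle z\rangle^\nu\big((\delta/d)^\eta+md\big)\qquad\text{on }\{d\ge C\delta\}. \tag{3.5}$$
*Moreover $|\Theta|\le Cm\langle z\rangle^\nu$, and $|\Theta(z)-\Theta(z')|\le Cm|z-z'|^{1/2}$ for $|z|,|z'|\le2N$.*

*Proof.* Take $C_1$ large. Cover $\{d\ge C_1\delta\}$ by spherical discs $U_i$ of bounded overlap, whose radii $\rho_i$ are a small fixed multiple of their distance to $A$. Let $\chi_i$ be smooth functions supported in $U_i$, with spherical gradients $O(1/\rho_i)$ and sum 1 on this set.

Apply Lemma 3.2 in the chart $z$ or $-1/z$. It provides holomorphic functions $\Phi_i$ on $U_i\setminus\{\infty\}$ with
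$$|\Phi-\Phi_i|\le C\langle z\rangle^\nu\big((\delta/\rho_i)^\eta+m\rho_i\big).$$
By (2.6) and (3.3), a change of chart stays within this error.

Put $\tilde\Phi=\sum\chi_i\Phi_i$. Then $|\tilde\Phi-\Phi|$ obeys the bound in (3.5). On $\{d>C_1\delta\}$ we have $\bar\partial\tilde\Phi=\sum(\Phi_i-\Phi)\bar\partial\chi_i$, and elsewhere $\bar\partial\tilde\Phi=O(1/\delta)$. So $\bar\partial\tilde\Phi=h_1+h_2$, where
$$|h_1|\le C\langle z\rangle^{\nu-2}\delta^\eta(\delta+d)^{-1-\eta},\qquad |h_2|\le Cm\langle z\rangle^{\nu-2}.$$

The operator
$$\mathcal Th(z)=\frac1\pi\int\frac{h(\zeta)}{z-\zeta}\Big(\frac{1+z\bar\zeta}{1+|\zeta|^2}\Big)^{\nu+1}dA(\zeta)$$
is a right inverse of $\bar\partial$. If $|h|\le\langle\cdot\rangle^{\nu-2}b$, then
$$|\mathcal Th(z)|\le C\langle z\rangle^\nu\int_{S^2}\frac{b(\zeta)}{d(z,\zeta)}\,d\mathrm{vol}_{g_0}(\zeta).$$
Since $0<\eta<1$, this gives $|\mathcal Th_1|\le C\langle z\rangle^\nu(\delta/(\delta+d))^\eta$. The function $\Theta=\mathcal Th_2$ has the required bounds, because the Cauchy transform of a bounded function is locally $1/2$-Hölder. Finally, $\Pi=\tilde\Phi-\mathcal Th_1-\Theta$ is entire and $O(\langle z\rangle^\nu)$, so it is a polynomial as claimed. ∎

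The next lemma prevents the norm from concentrating near $A$, and fixes the phase of $\Pi$ there.

**Lemma 3.4.** *Consider a sequence of models with $m\to0$, each with a point $a\in\Lambda$ and a spinor $X$. Let $b\in\mathbb C$. Suppose that for every fixed $L$, eventually, $X$ is an $\{a\}$-solution in $D(a,L\delta)$ with $|F|\le C(\delta+|z-a|)^{-1/2}$, and*
$$|(z-a)F^2-b|\le C(\delta/|z-a|)^\eta+o(1)\qquad\text{for }C\delta\le|z-a|\le L\delta.$$
*Then one of the following holds:*

(i) *$b=0$, and $X\to0$ uniformly in $D(a,L\delta)$ for every $L$;*

(ii) *$\tau_ab>0$, and $|X(c)|$ stays bounded away from zero at all corners $c$ at $a$.*

*Proof.* Every subsequence has a further subsequence along which the rescaled spinors converge to an $\{a\}$-solution $X_\infty$ on a rhombic tiling. Its function $F$ satisfies $(z-a)F^2\to b$ at infinity.

On this tiling, consider any $\{a\}$-solution with $F=O(|z|^{-1/2})$ that vanishes at a corner at $a$. By Lemma 3.1, $Q_a\ge0$. Hence (3.2) holds for cutoffs equal to 1 near $a$, with $w=a$ omitted on the left and without the last term. For a cutoff at radius $r$, its right side is $O(1/r)$. Thus $E_w=0$ for all $w\ne a$, and $F$ is locally constant. Since $F$ changes sign around $a$, it vanishes.

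It follows that $\Gamma_a$ is nonzero at each corner at $a$, and that $X_\infty=t\Gamma_a$ for some real $t$. Then $b=\tau_at^2$, which gives the alternative. ∎

From now on we write
$$\kappa(\rho)=(\delta/\rho)^\eta+m\rho^{1/2}.$$
We let $\varepsilon_0>0$ be a small constant, which will be decreased finitely many times, and we assume $m\le\varepsilon_0$.

**Proposition 3.5.** *Let $A=\{a,a'\}$ consist of a vertex and a face, in either order, with $r=|a-a'|\ge\delta/\varepsilon_0$. Every nonzero $A$-solution has a real multiple $X$ such that $\|X\|\asymp r^{1/2}$, $|X(c)|\asymp1$ at the corners at $a$ and $a'$, and*
$$F(z)=\Big(\frac{\tau_a(a-a')}{(z-a)(z-a')}\Big)^{1/2}\big(1+O(\kappa(|z-a|))\big),\qquad C\delta\le|z-a|\le r/2. \tag{3.6}$$

*Proof.* Normalize by $\|X\|=r^{1/2}$. In Proposition 3.3 the polynomial $\Pi$ is constant. The number $b=(\Pi+\Theta(a))^2/(a-a')$ is bounded.

We claim that $\tau_a\operatorname{Re}b$ and the corner values $|X(c)|$ are bounded below. Otherwise this fails along a sequence with $m\to0$, $r/\delta\to\infty$ and $b\to b_*$. Lemma 3.4 applies at $a$ with $b_*$, and at $a'$ with $-b_*$.

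Suppose $b_*=0$. Then the quantity in the definition of $\|X\|$ is $o(r^{1/2})$ within distance $L\delta$ of $A$. By (3.5) it is at most $(CL^{-\eta}+o(1))r^{1/2}$ elsewhere. For large $L$ this contradicts the normalization. So case (ii) of Lemma 3.4 holds at both points, which proves the claim.

For $|z-a|\asymp\rho$ with $|z-a|\le 2r/3$, (3.5) now gives
$$F=(\Pi+\Theta(a))\,P^{-1/2}\big(1+O(\kappa(\rho))\big).$$
Apply parts (i) and (iii) of Lemma 2.2 on a $\rho$-contour about $a$. We obtain $0=\frac12\operatorname{Re}(2\pi ib)+O(\kappa(\rho))$. Hence $b/|b|=\tau_a+O(\kappa(\rho))$ for every $\rho\in[C\delta,r/2]$. Dividing $X$ by $|b|^{1/2}$ gives (3.6). ∎

**Lemma 3.6.** *Let $u,u'$ be adjacent vertices, and let $p$ be a face with $1/2\le|u-p|\le3$. Let $Y,Y'$ be the multiples of $X_{\{u\},p}$ and $X_{\{u'\},p}$ from Proposition 3.5. There is a real $\lambda$ with $|\lambda|\asymp1$ such that*
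$$|F_{Y'}-\lambda F_Y|\le C\delta|z-u|^{-3/2}\qquad\text{for }C\delta\le|z-u|\le|u-p|/2.$$

*Proof.* The two double covers can be identified outside $D(u,C\delta)$. Choose $\lambda$ so that $W=Y'-\lambda Y$ vanishes at one corner at $p$. By Proposition 3.5, $|\lambda|\asymp1$. Extend $W$ by zero near $u$, and use the weights $k_u=3$ and $k_p=1$, so that $\nu=1$. It suffices to prove $\|W\|\le C\delta$.

Suppose that $\|W\|/\delta\to\infty$ along a sequence with $m\to0$, and apply Proposition 3.3 to $W/\|W\|$. Near $u$ we have $|F_W|\le C(\delta+|z-u|)^{-1/2}$. So the weighted size of $W$ in $D(u,L\delta)$ is $O(L\delta)=o(\|W\|)$. Evaluating (3.5) at $|z-u|=L\delta$ and letting $L\to\infty$ shows that $\Pi(u)\to0$.

At $p$, the vanishing corner value forces case (i) of Lemma 3.4. So $\Pi(p)\to0$, and the weighted size of $W$ in $D(p,L\delta)$ is also $o(\|W\|)$. As $\deg\Pi\le1$, we get $\Pi\to0$. Then (3.5) gives $1\le CL^{-\eta}+o(1)$, which is false for large $L$. ∎

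We can now move a spin. Let $\delta/\varepsilon_0\le\rho\le1/5$, and let $u,u'$ be vertices with $|u-u'|\le\rho/4$. Choose:

- a face $p$ with $1\le|p-u|\le2$;
- a $\rho$-contour $\gamma$ about $u$;
- a simple lattice path $u=a_0,\dots,a_l=u'$ within $O(\delta)$ of the segment $[u,u']$, so that $l=O(\rho/\delta)$;
- faces $v_k$ containing $a_k$ and $a_{k+1}$.

Let $h(a,z)$ be defined for $|a-u|\le\rho/2$ and $|z-u|\le2\rho$. Assume that it is holomorphic in $z$, that $h(a,a)=1$, and that $|h|+\rho|\nabla_ah|\le C$. Put
$$f_a(z)=\frac{i\,h(a,z)}{\sqrt{z-a}},\qquad y_a(z)=\frac1{\sqrt{z-a}}\Big(\frac{a-p}{z-p}\Big)^{1/2}.$$

**Proposition 3.7.** *Let $B$ be an odd set of vertices outside $D(u,2\rho)$, and let $\varepsilon\ge\delta/\rho$ be sufficiently small. Suppose that for each $k$, some real multiples of $X_{B,v_k}$ and $X_{\{a_k\},p}$ satisfy, respectively,*
$$F=f_{a_k}+O(\varepsilon\rho^{-1/2}),\qquad F=y_{a_k}+O(\varepsilon\rho^{-1/2}) \tag{3.7}$$
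*on the kites along $\gamma$. Then*
$$\log\frac{\mathbf E[\sigma_{u'}\sigma_B]}{\mathbf E[\sigma_u\sigma_B]}=\Omega+\frac12\operatorname{Re}\int\partial_zh(a,a)\,da+O(\varepsilon), \tag{3.8}$$
*where the integral is along the path, and $\Omega$ does not depend on $B$, $h$ or $\varepsilon$.*

By (3.6), the second condition in (3.7) always holds with $\varepsilon=\kappa(\rho)$.

*Proof.* Call the two multiples $X_k$ and $Y_k$. Fix $z_*\in\gamma$, and rescale $Y_k$ by a positive factor so that $|F_{Y_k}(z_*)|=|y_{a_k}(z_*)|$. This preserves (3.7), and it determines $Y_k$ up to sign independently of $B$, $h$ and $\varepsilon$.

Write $|X|_\gamma=(\rho/\delta)^{1/2}\max_\gamma|X|$, so that $|[X,Y]|\le C|X|_\gamma|Y|_\gamma$. By Lemma 3.6, $F_{Y_{k+1}}=\lambda F_{Y_k}+O(\delta\rho^{-3/2})$ along $\gamma$ for some real $\lambda$. Evaluation at $z_*$ gives $|\lambda|=1+O(\delta/\rho)$, and (3.7) gives $\lambda>0$. Therefore
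$$|Y_{k+1}-Y_k|_\gamma\le C\delta/\rho.$$

By (2.4) and Lemma 2.2(ii),
$$\frac{\mathbf E[\sigma_{a_{k+1}}\sigma_B]}{\mathbf E[\sigma_{a_k}\sigma_B]}=\left|\frac{[X_k,Y_{k+1}]}{[X_k,Y_k]}\right|\cdot\left|\frac{Y_k(a_k,v_k)}{Y_{k+1}(a_{k+1},v_k)}\right|.$$
The logarithms of the last factors go into $\Omega$. By Lemma 2.2(iii), $[X_k,Y_k]=-\pi+O(\varepsilon)$. Hence the logarithms of the first factors add up to
$$-\frac1\pi\sum_k[f_{a_k}^\sharp,\,Y_{k+1}-Y_k]+O(\varepsilon).$$

Write $Y_k=y_{a_k}^\sharp+e_k$, where $|e_k|_\gamma\le C\varepsilon$. Since $|f_{a_{k+1}}^\sharp-f_{a_k}^\sharp|_\gamma\le C\delta/\rho$, summation by parts gives
$$\sum_k[f_{a_k}^\sharp,e_{k+1}-e_k]=O(\varepsilon).$$
By Lemma 2.2(iii), the remaining sum is within $O(\delta/\rho)$ of
$$-\frac1{2\pi}\operatorname{Re}\int\Big(\oint f_a\,\partial_ay_a\,dz\Big)da=\operatorname{Re}\int\Big(\frac12\partial_zh(a,a)+\frac1{4(a-p)}\Big)da.$$
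The equality follows by taking the residue at $z=a$. The term containing $p$ also goes into $\Omega$. ∎

## 4. A special case: $n=2$

**Proposition 4.1.** *Under Assumption 1.1, (1.5) holds for $n=2$, uniformly as $\delta\to0$ and $d(u_1,u_2)/\delta\to\infty$.*

*Proof.* Put $\mathcal E(u,q)=\log\mathbf E[\sigma_u\sigma_q]+\frac14\log d(u,q)$, and
$$\square(u,u';q,q')=\mathcal E(u,q)-\mathcal E(u',q)-\mathcal E(u,q')+\mathcal E(u',q').$$

*Step 1: a short move.* Let $r=d(u,\{q,q'\})\ge C\delta$, and let $d(u,u')$ be at most a small constant times $r$. Choose a chart containing the four points, and $\rho\asymp r$ with $|u-q|,|u-q'|\ge5\rho$. By (3.6), Proposition 3.7 applies to $B=\{q\}$ with
$$h(a,z)=\Big(\frac{a-q}{z-q}\Big)^{1/2},\qquad\varepsilon=\kappa(\rho).$$
The integral term in (3.8) equals $-\frac14\log(|u'-q|/|u-q|)$. Subtract the same formula for $q'$. Then $\Omega$ cancels, as do the factors relating $d$ to the Euclidean distance. Thus
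$$|\square(u,u';q,q')|\le C\kappa(r). \tag{4.1}$$

*Step 2: summation over scales.* We claim that, for large $L$,
$$|\square(u,u';q,q')|\le C(L^{-\eta}+m)\qquad\text{if }d(\{u,u'\},\{q,q'\})\ge L\delta. \tag{4.2}$$

Starting at $u$, follow a great circle whose direction makes an angle of at least $\pi/2$ with the directions towards both $q$ and $q'$. By the spherical law of cosines, at time $t\le\pi/2$ the distance to $\{q,q'\}$ is comparable to $d(u,\{q,q'\})+t$. At time $\pi/2$ we reach the set of points at spherical distance at least $\pi/2$ from $q$ and $q'$. This set is an intersection of two closed hemispheres, so any two of its points are joined in it by a path of bounded length. Do the same from $u'$.

We have joined $u$ to $u'$ by a path that can be cut into moves as in Step 1. There are boundedly many moves at each dyadic distance $r\ge L\delta/C$ from $\{q,q'\}$. Since $\square$ is additive along the path, summing (4.1) proves (4.2).

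*Step 3: reduction to the lattice scale.* Let $d(u,q)\ge10L\delta$. Choose vertices $u_1,u_2$ so that $u,u_1,u_2$ have mutual distances in $[L\delta,3L\delta]$, and choose $q_1,q_2$ near $q$ in the same way. Put
$$2W(u)=\mathcal E(u,u_1)+\mathcal E(u,u_2)-\mathcal E(u_1,u_2),$$
and define $W(q)$ likewise. Then
$$2W(u)+2W(q)-2\mathcal E(u,q)=\square(u,u_2;u_1,q)+\square(q,q_2;q_1,u)+\square(u,q;u_2,q_2).$$
By (4.2), the right side is $O(L^{-\eta}+m)$.

*Step 4: freezing the geometry.* Fix $L$ and let $\delta\to0$. Along subsequences, the model near $u$ converges to a critical isoradial model. By Griffiths' inequalities, the correlation of any two of $u,u_1,u_2$ lies between its free and wired values in $D(u,L'\delta)$, for every large $L'$. By (I1), it therefore converges to the infinite-volume isoradial value.

In the metric $g_0$, the circumradii near $u$ are $(1+o(1))e^{-\varphi(u)}R_u$. So (I1) shows that each of the three terms in $2W(u)$ equals
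$$2\log\mathcal C+\tfrac14\log\big(e^{-\varphi(u)}R_u\big),$$
up to an error that tends to zero as $\delta\to0$ and then $L\to\infty$. The same expression thus approximates $2W(u)$, and the analogous one approximates $2W(q)$. Inserting these in Step 3 gives (1.5) for $n=2$. ∎

## 5. Proof of Theorem 1.3

We first identify the spinor with $n$ branch points. The formula is a full-plane counterpart of the explicit solutions in [6]. For distinct points $z_1=a,z_2,\dots,z_n$, put
$$h(a,z)=\frac1{\mathcal Z}\sum_{s:\,s_1=1}\pi_s\prod_{j\ge2}\Big(\frac{z-z_j}{a-z_j}\Big)^{s_j/2},\qquad f_a(z)=\frac{i\,h(a,z)}{\sqrt{z-a}},$$
with $\pi_s$ and $\mathcal Z$ as in (2.2). Then $h(a,a)=1$, and differentiation gives
$$\partial_zh(a,a)=2\,\partial_a\log\mathcal Z. \tag{5.1}$$

**Lemma 5.1.** *Let Assumption 1.1 hold. Let a face $v=z_1$ and vertices $B=\{z_2,\dots,z_n\}$ have mutual distances bounded below. Then a real multiple of $X_{B,v}$ satisfies $F=f_v+o(1)$, uniformly on bounded sets at a fixed positive distance from these points.*

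*Proof.* It suffices to argue along subsequences, so we may assume that the points converge. Let $P=\prod_j(z-z_j)$. Consider the real vector space $\mathcal H$ of functions $f=\Pi/\sqrt P$, with $\deg\Pi\le n/2-1$, for which the coefficient of $(z-z_j)^{-1/2}$ is imaginary for $j=1$ and real for $j\ge2$.

The residues of $f^2$ sum to zero, since $f^2=O(z^{-2})$. Those at $z_2,\dots,z_n$ are nonnegative. So if the coefficient at $z_1$ vanishes, all of them vanish, and $\Pi=0$. Hence $\dim\mathcal H\le1$.

Next we check that $f_{z_1}\in\mathcal H$. Each term of $f_{z_1}\sqrt P$ is a polynomial of degree $n/2-1$, and the coefficient at $z_1$ is $i$. Fix $k\ge2$, and put $t_j=((z_k-z_j)/(z_1-z_j))^{1/2}$. Only terms with $s_k=-1$ contribute to the coefficient at $z_k$, which equals
$$\pm\frac{|z_1-z_k|^{-1/2}}{\mathcal Z}\sum_{s'}\pi_{s'}\prod_{j\ne1,k}\Big(\frac{t_j}{|t_j|}\Big)^{s_j'}.$$
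Here $s'$ runs over the zero-sum sign vectors on the other $n-2$ points. The symmetry $s'\mapsto-s'$ shows that this number is real.

Now normalize $X_{B,v}$ by $\|X\|=1$, and pass to a subsequence along which the polynomial in Proposition 3.3 converges. Then $F\to\Pi/\sqrt P$ away from the marked points. Lemma 3.4, applied at each of them, shows that the limit lies in $\mathcal H$. If it were zero, case (i) of that lemma and (3.5) would give $1\le CL^{-\eta}+o(1)$ for every $L$. So the limit is a nonzero real multiple of $f_{z_1}$. ∎

*Proof of Theorem 1.3.* Let $\mathcal R_n$ be the left side of (1.5) divided by $\prod_j(\mathcal CR_{u_j}^{1/8})\,\mathcal S_g$. We use induction on $n$, the case $n=2$ being Proposition 4.1.

Fix a compact set of configurations of distinct points, and a sufficiently small $\rho>0$. Move one point from $u$ to $u'$, with $|u-u'|\le\rho/4$, and let $B$ be the set of the other points. By Lemma 5.1, Proposition 3.7 applies with $\varepsilon=o(1)$. By (5.1), the integral term in (3.8) is the increment of $\frac12\log\mathcal Z$. Subtract (3.8) for the set $\{q\}$, where $q\in B$. Using (2.2) and Proposition 4.1, we find
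$$\frac{\mathcal R_n(u',B)}{\mathcal R_n(u,B)}=(1+o(1))\frac{\mathcal R_2(u',q)}{\mathcal R_2(u,q)}=1+o(1).$$

The space of $n$ distinct points on the sphere is connected. Thus any two configurations in a compact set are joined by a bounded number of such moves within a larger compact set. Consequently, the oscillation of $\log\mathcal R_n$ on each compact set tends to zero.

It remains to find the constant. Write $U=\{u_1,\dots,u_n\}$. Griffiths' inequality and Newman's Gaussian inequality [16] state that
$$\mathbf E[\sigma_{u_1}\sigma_{u_2}]\,\mathbf E[\sigma_{U\setminus\{u_1,u_2\}}]\le\mathbf E[\sigma_U]\le\sum_{j=2}^n\mathbf E[\sigma_{u_1}\sigma_{u_j}]\,\mathbf E[\sigma_{U\setminus\{u_1,u_j\}}].$$
Keep $u_2,\dots,u_n$ near fixed distinct points, and let $u_1$ be at a small distance $t$ from $u_2$. By the induction hypothesis, the term $j=2$ has order $t^{-1/4}\delta^{n/8}$. The other terms are $O(\delta^{n/8})$, uniformly in $t$. From (1.3),
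$$\frac{\mathcal S_g(u_1,\dots,u_n)}{\mathcal S_g(u_1,u_2)\,\mathcal S_g(u_3,\dots,u_n)}\to1\qquad\text{as }t\to0.$$
So at these configurations $\mathcal R_n\to1$ when $\delta\to0$ and then $t\to0$. Together with the oscillation bound, this proves (1.5). ∎

*Proof of Corollary 1.4.* Let the icosahedron have side $\ell$ and inradius $H$, so that $\ell/(\sqrt3H)=3-\sqrt5$. Let $y$ lie in a face and $x=y/|y|$. The differential of the radial projection at $y$ is $|y|^{-1}$ times the orthogonal projection onto $x^\perp$.

Up to factors $1+O(\delta)$, a projected triangle therefore has sides $\ell\delta|y|^{-1}(1-(x\cdot t_i)^2)^{1/2}$ and area $\frac{\sqrt3}4\ell^2\delta^2H|y|^{-3}$. The ratio of two sides is at least $H>0.79>1/\sqrt2$, so the triangles are uniformly acute.

The circumradius is the product of the sides divided by four times the area, which is $\delta\varrho(x)+O(\delta^2)$. The function $\varrho$ is smooth on each face, and it is continuous across the edges by reflection symmetry. Hence $\omega=O(\delta)$, and Theorem 1.3 applies by Remark 1.2. ∎

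## 6. Proof of Theorem 1.5

*Step 1: the triangulation.* Start from the icosahedral triangulation, in a chart whose origin is the centre of an icosahedral face. Fix $r_0$ so that $D(0,2r_0)$ lies inside this face. In this disc the vertices are the image of a triangular lattice under a fixed diffeomorphism. Select the vertices in the disc that belong to a sublattice of three times the spacing, and shift them by $\theta\delta^{3/2}$ in the real direction. Here $\theta>0$ is a small constant. Then Assumption 1.1(a) holds and $\omega=O(\delta^{1/2})$.

The two triangles at an edge $e$ contain at most one shifted vertex. If they contain none, then $\alpha_e-\beta_e=O(\delta)$. Otherwise
$$\alpha_e-\beta_e=\theta\delta^{1/2}b(z)+O(\delta),$$
where $b$ is one of finitely many smooth functions, according to the position of $e$ relative to that vertex. These functions have no common zero. Indeed, if $e$ is opposite to the shifted vertex, only the angle at that vertex changes. Its gradient points towards the circumcentre, and the six circumcentres do not all lie in vertical directions.

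The coupling (1.2) is $\frac12\operatorname{arsinh}$ of the mean of $\cot\alpha_e$ and $\cot\beta_e$, while (1.4) is the mean of their images under $\frac12\operatorname{arsinh}$. By strict concavity,
$$J_e-J_e^\circ=k(\alpha_e)(\alpha_e-\beta_e)^2+O(|\alpha_e-\beta_e|^3)$$
with $k$ smooth and positive. Fix $\theta$ so small that $m\le\varepsilon_0$ for small $\delta$. By Lemma 2.1, the measures that put mass $|u-u'|\Delta_e$ at each edge $e=uu'$ converge in $D(0,2r_0)$ to $\mu\,dA$, where $\mu$ is smooth and strictly positive. From now on constants may depend on $\theta$ and $r_0$.

*Step 2: the limiting equation.* Suppose that the functions $F$ of some solutions converge locally uniformly to $f$, away from their branch points. By (2.5), the contribution of one kite to $\sum_c\xi\operatorname{Re}(\xi\nabla_cF)$ is
$$2\Delta_e\big(\xi_3\operatorname{Re}(F\xi_4)-\xi_4\operatorname{Re}(F\xi_3)\big)+O(\delta^3)=-i|u-u'|\Delta_e\bar F+O(\delta^3).$$
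Passing to the limit in (3.4), with the help of (3.3), gives
$$\bar\partial f=\mu\bar f. \tag{6.1}$$

*Step 3: expansion at a small scale.* Fix a small $r>0$ and put $\rho=r/6$. Choose vertices $u\to0$, $u'\to r/30$ and $q_\pm\to\pm r$. Make the choices preceding Proposition 3.7, with $p\to3/2$.

Let $(a,a')$ be $(v_k,q_\pm)$ or $(a_k,p)$, and normalize the corresponding solution as in Proposition 3.5. Write $F=G_\delta f_0$, where $f_0=(\tau_a(a-a')/P)^{1/2}$. The functions $G_\delta$ are bounded, and by Lemma 3.2 they are asymptotically equicontinuous away from $a,a'$. So every sequence of such choices has a subsequence along which $a$ converges and $G_\delta\to G$ locally uniformly there.

By (3.5) and (3.6), $|G(z)-1|\le C|z-a|^{1/2}$ in $D(0,2r_0)$, with $C$ independent of $r$. By (6.1), $\bar\partial G=\mu\bar G\,\bar f_0/f_0$. This equation holds across the branch points, because $G$ and the right side are bounded. For $2r\le|\zeta|\le r_0$ it gives
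$$\bar\partial G(\zeta)=O\big(|\zeta|^{1/2}+r/|\zeta|\big)+\begin{cases}\pm\mu(0)\,\zeta^2/|\zeta|^2,&a'=q_\pm,\\ \mu(0)\,\zeta/|\zeta|,&a'=p.\end{cases}$$

For $|z|\le r/2$, the Cauchy–Pompeiu formula in $D(0,r_0)$ yields
$$G(z)=1-\frac{z-a}\pi\int_{2r<|\zeta|<r_0}\frac{\bar\partial G(\zeta)}{\zeta^2}\,dA(\zeta)+O(r).$$
Put $M=2\mu(0)\log(1/r)$. If $a'=q_\pm$, we obtain $G(z)=1\mp M(z-a)+O(r)$. If $a'=p$, the main term has zero angular mean, and $G(z)=1+O(r)$.

*Step 4: conclusion.* For all small $\delta$, condition (3.7) thus holds with $B=\{q_\pm\}$, $\varepsilon=r$ and
$$h(a,z)=\Big(\frac{a-q_\pm}{z-q_\pm}\Big)^{1/2}\big(1\mp M(z-a)\big).$$
Subtracting the two instances of (3.8), we get
$$\square(u,u';q_+,q_-)=\frac{\mu(0)}{15}\,r\log\frac1r+O(r).$$
For a sufficiently small fixed $r$, this stays bounded away from zero as $\delta\to0$. If weights $w_\delta$ as in the theorem existed, they would cancel in $\square$, and $\square$ would tend to zero. Hence no such weights exist. ∎

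## References

1. R. C. Brower and E. K. Owen, *Ising model on the affine plane*, Phys. Rev. D **108** (2023), 014511.
2. R. C. Brower and E. K. Owen, *The Ising model on $\mathbb S^2$*, arXiv:2407.00459.
3. R. C. Brower, G. T. Fleming, J.-Y. Lin, N. Matsumoto and R. Misra, *Ising on $\mathbb S^2$ – the affine conjecture*, arXiv:2503.05621.
4. D. Chelkak, *Ising model and s-embeddings of planar graphs*, Ann. Sci. Éc. Norm. Supér. **57** (2024); arXiv:2006.14559.
5. D. Chelkak, D. Cimasoni and A. Kassel, *Revisiting the combinatorics of the 2D Ising model*, Ann. Inst. Henri Poincaré D **4** (2017), 309–385.
6. D. Chelkak, C. Hongler and K. Izyurov, *Conformal invariance of spin correlations in the planar Ising model*, Ann. of Math. **181** (2015), 1087–1138.
7. D. Chelkak, K. Izyurov and R. Mahfouf, *Universality of spin correlations in the Ising model on isoradial graphs*, Ann. Probab. **51** (2023), 840–898; arXiv:2104.12858.
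8. D. Chelkak and S. Smirnov, *Universality in the 2D Ising model and conformal invariance of fermionic observables*, Invent. Math. **189** (2012), 515–580.
9. D. Chelkak and Y. Wei, *Strong RSW estimates for the FK-Ising model on s-embeddings*, arXiv:2610.11990.
10. P. Di Francesco, H. Saleur and J.-B. Zuber, *Critical Ising correlation functions in the plane and on the torus*, Nuclear Phys. B **290** (1987), 527–581.
11. J. Dubédat, *Dimers and families of Cauchy–Riemann operators I*, J. Amer. Math. Soc. **28** (2015), 1063–1167.
12. L. P. Kadanoff and H. Ceva, *Determination of an operator algebra for the two-dimensional Ising model*, Phys. Rev. B **3** (1971), 3918–3939.
13. M. Lis, *Circle patterns and critical Ising models*, Comm. Math. Phys. **370** (2019), 507–530.
14. R. Mahfouf, *Universality of Ising spin correlations on critical doubly-periodic graphs*, arXiv:2510.25019.
15. R. Mahfouf, *From the planar Ising model to quasiconformal mappings*, arXiv:2512.20361.
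16. C. M. Newman, *Gaussian correlation inequalities for ferromagnets*, Z. Wahrsch. Verw. Gebiete **33** (1975), 75–93.
17. S. C. Park, *Conformal invariance of the FK-Ising model on Lorentz-maximal s-embeddings*, arXiv:2512.10142.
18. J. Völler, G. Makris, F. Hassler and S. Wessel, *Spectral optimization of spherical lattices and applications to classical and quantum interacting spin systems*, arXiv:2610.12663.
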